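\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{thmCite}{Theorem}
\renewcommand{\thethmCite}{\Alph{thmCite}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{openq}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\title{The Willmore Energy Landscape of Closed Surfaces\\ Has Bounded Depth}
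\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a version of the Smale--Hirsch theorem with control of the Willmore energy. Any two regularly homotopic immersions of a closed surface $\Sigma$ into $\R^3$ can be joined by a regular homotopy whose energy exceeds the larger of their energies by at most $C(3-\chi(\Sigma))$. Here $C$ is an absolute constant; in particular, it does not depend on the energy level. The same holds for families of any dimension $k$, with $C$ depending only on $k$. Consequently, every homotopy or homology class of a sublevel set that is trivial in the space of all immersions becomes trivial after a bounded increase of energy. The proof scales the mean curvature half-density down to zero, closes the periods with a bounded number of ends, and removes ends and branch points by surgery at a single small scale.
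\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

\subsection{The Willmore Energy}
Throughout, $\Sigma$ is a closed connected surface, orientable or not, and
\[
m:=3-\chi(\Sigma)\geq 1 .
\]
The Willmore energy of an immersion $f:\Sigma\to\R^3$ with mean curvature $H=\frac12(\kappa_1+\kappa_2)$ is
\[
W(f):=\int_\Sigma H^2\,d\mu_f .
\]
It is invariant under similarities and reparametrizations, and it is at least $4\pi$. We give the space $\Imm(\Sigma,\R^3)$ of smooth immersions the $C^\infty$-topology and study the sublevel sets
\[
I(\omega):=\{f\in\Imm(\Sigma,\R^3)\mid W(f)\leq\omega\}.
\]

\subsection{The Willmore Energy Landscape}
The topology of the whole space of immersions is classical. Let $\Mon(\Sigma)$ be the space of continuous, fiberwise injective linear maps $T\Sigma\to\R^3$.

\begin{thmCite}[\cite{Smale,Hirsch}]\label{thm_SH}
The map $\Imm(\Sigma,\R^3)\to\Mon(\Sigma)$, $f\mapsto df$, is a weak homotopy equivalence. It also holds in the following relative form. Let $Q$ be a simplex and $\Delta$ a closed disk. Suppose that immersions of $\Delta$ are given over $\partial Q$ and, compatibly, immersions of a neighborhood of a collar of $\partial\Delta$ are given over all of $Q$. Then every family $Q\to\Mon(\Delta)$ extending their differentials is homotopic, relative to $\partial Q$ and the collar, to the differential of a family of immersions extending them.
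\end{thmCite}

In particular, $\Imm(\Sigma,\R^3)$ has $2^{2-\chi(\Sigma)}$ regular homotopy classes \cite{JT}. The space of immersions of a disk with a prescribed collar is either empty or weakly equivalent to $\Omega^2SO(3)$.

The sublevel sets have more topology than the whole space. For spheres, $I(\omega)$ has two regular homotopy classes if $4\pi\leq\omega\leq8\pi$. This follows from the convergence of the Willmore flow \cite{KS}, the quadruple point theorem \cite{MB} and the Li--Yau inequality \cite{LY}. M\"ader-Baumdicker and Seidel found two further classes.

\begin{thmCite}[\cite{MBS}]\label{thm_MBS}
For $\Sigma=\Sp^2$ and $\omega\in(8\pi,12\pi]$, the set $I(\omega)$ has four regular homotopy classes. Two of them contain no round sphere. Both contain immersions with energy arbitrarily close to $8\pi$.
\end{thmCite}

Thus the landscape has valleys that can be left only by climbing at least $4\pi$. The proof of Theorem~\ref{thm_MBS} combines the classification of blow-ups of the Willmore flow \cite{LN} with an invariant of immersions without triple points \cite{Seidel}. As explained in \cite[Section~1.7]{MBS}, this approach cannot go beyond $16\pi$.

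How far does one have to climb in general? Theorem~\ref{thm_SH} gives no answer, because $I(\omega)$ is far from compact. To our knowledge, no bound was known at high energy, even for spheres and even by a function of $\omega$. For comparison, Nabutovsky \cite{Nab} showed that for a curvature-type functional on embedded hyperspheres of high dimension, the corresponding barriers are not bounded by any computable function.

\subsection{Main Results}
We show that the barriers of the Willmore energy are bounded by an additive constant. This holds for every surface, at every energy level and in every dimension of families.

\begin{theorem}\label{thm_main}
For every $k\geq0$ there is a constant $C_k$, depending only on $k$, with the following property. Let $\Sigma$ be a closed connected surface and $\omega\geq0$. Let $(K,L)$ be a finite CW pair with $\dim K\leq k$, where $L$ may be empty. Then every continuous map
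\[
f:K\to\Imm(\Sigma,\R^3)\qquad\text{with}\qquad f(L)\subseteq I(\omega)
\]
is homotopic relative to $L$ to a map into $I\big(\omega+C_k\,(3-\chi(\Sigma))\big)$.
\end{theorem}

We take $1\leq C_0\leq C_1\leq\cdots$. The case of an interval reads as follows.

\begin{cor}\label{cor_path}
Every regular homotopy from $f_0$ to $f_1$ can be deformed, with fixed ends, into a regular homotopy $f_t$ with
\[
W(f_t)\leq\max\{W(f_0),W(f_1)\}+C_1\,(3-\chi(\Sigma))\qquad\text{for all }t\in[0,1].
\]
\end{cor}

By Theorem~\ref{thm_MBS}, the constant $C_1$ cannot be smaller than $4\pi$. Up to a bounded shift of the energy, Theorem~\ref{thm_main} also determines the homology of all high sublevel sets.

\begin{cor}\label{cor_homology}
Let $\omega\geq C_km$. With any coefficients, inclusion induces an isomorphism
\[
\operatorname{image}\Big(H_k\big(I(\omega)\big)\to H_k\big(I(\omega+C_{k+1}m)\big)\Big)\ \cong\ H_k\big(\Imm(\Sigma,\R^3)\big).
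\]
In particular, for $\omega\geq C_0m$, exactly $2^{2-\chi(\Sigma)}$ regular homotopy classes of $I(\omega+C_1m)$ meet $I(\omega)$.
\end{cor}

In terms of persistent homology, the finite bars of $W$ in degree $k$ have length at most $C_{k+1}m$, and the infinite bars start at or below $C_km$. In particular, the min-max value of $W$ over any free homotopy class of $k$-dimensional families is at most $C_km$. Rivi\`ere asked for the study of these values, and of $W$ as a Morse function on the space of immersed spheres \cite[Open Problems~6 and~7]{Riv}.

\subsection{Avoidable Singularities}
In \cite{MBS}, a singularity of the Willmore flow of spheres is called avoidable if the initial surface can be joined to a Willmore sphere at strictly lower energy. The two extra classes of Theorem~\ref{thm_MBS} consist of surfaces for which this is impossible. By Corollary~\ref{cor_path}, every singularity is avoidable up to an absolute constant: every immersed sphere $f$ can be joined to a round sphere with energy at most $W(f)+C_1$.

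More generally, the following deformation can replace the gradient flow in topological arguments.

\begin{prop}\label{prop_flow}
Let $K$ be a compact polyhedron of dimension $k$ and let $f_0:K\to\Imm(\Sigma,\R^3)$ be continuous. Then there is a homotopy $f_t$, $t\in[0,1]$, such that for all $x\in K$ and all $t$,
\[
W(f_t(x))\leq W(f_0(x))+3C_{k+1}m\qquad\text{and}\qquad W(f_1(x))\leq C_km .
\]
\end{prop}

\subsection{Related Work and Open Questions}
The case $k=0$ of Theorem~\ref{thm_main} is essentially known, since Kusner \cite{Kus} constructed comparison surfaces in each regular homotopy class. What is new is the control of homotopies, uniformly in $\omega$.

We use the spin transformations of Kamberov, Pedit and Pinkall \cite{KPP}. The idea of lowering $W$ by scaling the mean curvature half-density is due to Crane, Pinkall and Schr\"oder \cite{CPS}, who use it as a numerical flow; see also \cite{HP}. Spinors with poles are the standard description of ends of minimal surfaces \cite{KSch}. For minimal surfaces, poles are used to solve period problems in \cite{Pirola}, and homotopy principles without bounds on the ends are proved in \cite{AFL}. Lemma~\ref{lem_isotropic} is a quaternionic variant of the second-order arguments for quadratic maps in \cite[Chapter~20]{AS}. Joining mutually orthogonal isotropic vectors is a familiar device in homological stability \cite{MvdK}. An analogue in spirit is Taubes' work on the stable topology of the Yang--Mills functional \cite{Taubes}.

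Our constants come from compactness arguments and are not explicit. We therefore obtain no sharp values, such as the $16\pi$ in Kusner's conjecture on sphere eversions. The homotopies do not preserve embeddedness.

\begin{openq}
Does Corollary~\ref{cor_path} hold with a constant independent of $\Sigma$?
\end{openq}

\section{Deforming Families of Immersions}
All results follow from the case of a single cell. Fix $k\geq0$ and let $P:=[-1,1]^k$. For $k=0$, the boundary $\partial P$ is empty.

\begin{prop}\label{prop_cube}
There is a constant $c_k$, depending only on $k$, such that every continuous map $f:P\to\Imm(\Sigma,\R^3)$ with $f(\partial P)\subseteq I(\omega)$ is homotopic relative to $\partial P$ to a map into $I(\omega+c_km)$.
\end{prop}

We begin with an outline. We keep the conformal structure of $f_y$ and multiply its mean curvature half-density by a factor $\tau(y)$, which is $1$ on $\partial P$ and $0$ away from $\partial P$. A surface with these data is obtained from a solution of a linear Dirac equation, provided that its periods vanish. In general no such solution exists, so we allow poles of bounded order at $m$ points. Then the space of solutions is large whatever the energy of $f_y$. The periods are quaternionic skew-Hermitian forms on this space, and such forms always have common isotropic vectors (Section~\ref{sec_periods}).

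This gives a family of surfaces with energy at most $\omega+3$, but with ends and branch points. After a perturbation, their number and orders are bounded in terms of $k$ and $m$ (Section~\ref{sec_branched}). Finally, we cut out disks of one small size around these points and refill them by Theorem~\ref{thm_SH}. After rescaling, all fillings can be taken from compact families that depend only on $k$. Each disk therefore costs a bounded amount of energy (Section~\ref{sec_surgery}).

\subsection{Notation and Normalization}
We identify $\R^3$ with the imaginary quaternions $\im\Hh$, with basis $\qi,\qj,\qk$. Fix distinct points $p_1,\dots,p_m\in\Sigma$, called the \emph{poles}, and coordinates $(x_1,x_2)$ centered at each of them. Put
\[
\Sigma^*:=\Sigma\setminus\{p_1,\dots,p_m\},\qquad \zeta:=x_1-\qi x_2,\qquad \ell:=2(3^k+1).
\]

After a small homotopy, $f$ is smooth on $P\times\Sigma$. Near each pole, replace $f_y$ by $f_y+\beta(|x|/\eps)(L_y-f_y)$. Here $L_y$ is the affine Taylor polynomial of $f_y$, and $\beta$ is a cutoff function equal to $1$ near $0$. The change is $O(\eps)$ in $C^1$, bounded in $C^2$, and supported in a set of area $O(\eps^2)$. Hence the straight-line homotopy is regular and changes $W$ by $O(\eps^2)$. Next, compose with the flows of cut-off linear vector fields so that $f_y$ becomes isometric near the poles. This does not change $W$.

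These homotopies keep $\partial P$ in $I(\omega+1)$, so they can be absorbed in a collar of $\partial P$. Since $P$ is contractible, we may therefore assume that $f(\partial P)\subseteq I(\omega+1)$ and
\begin{equation}\label{eq_flat}
df_y=q_j(y)\,\qj\,d\zeta\;q_j(y)^{-1}\quad\text{near }p_j
\end{equation}
for smooth maps $q_j:P\to\Sp^3\subseteq\Hh$. Choose a smooth function $\tau:P\to[0,1]$ with
\begin{equation}\label{eq_tau}
\tau=1\ \text{ on }\partial P,\qquad \tau(y)^2\,W(f_y)\leq\omega+2\ \text{ on }P .
\end{equation}
We write $g_y$ for the metric induced by $f_y$.

\subsection{Spin Transformations with Poles}
\begin{thmCite}[\cite{KPP}]\label{thm_KPP}
Let $f$ be an immersion of an oriented surface into $\im\Hh$ with unit normal $N$, area form $d\mu$ and $\Delta f=-2HN$. Let $\lambda$ be an $\Hh$-valued function with $df\wedge d\lambda+\rho\lambda\,d\mu=0$ for a real function $\rho$. Then $\bar\lambda\,df\,\lambda$ is closed. Where $\lambda\neq0$, every local primitive $F$ is an immersion with $H_F^2\,d\mu_F=(H+\rho)^2\,d\mu$.
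\end{thmCite}

We use the equation
\begin{equation}\label{eq_dirac}
df_y\wedge d\lambda+(\tau(y)-1)\,\lambda\,H_y\,d\mu_y=0 .
\end{equation}
The $2$-form $H_y\,d\mu_y$ does not depend on the local orientation, so \eqref{eq_dirac} makes sense on every $\Sigma$. It is elliptic and right $\Hh$-linear. Its solutions give surfaces with energy density $\tau^2H_y^2\,d\mu_y$. For $y\in\partial P$, the solution $\lambda=1$ gives back $f_y$.

We allow $\lambda$ to have poles of order $\ell$. Since $P$ is contractible and $\Sp^3$ is simply connected, there are smooth maps $\theta,\theta':P\times\Sigma^*\to\Hh\setminus\{0\}$ with $\theta=q_j\zeta^{-\ell}$ and $\theta'=q_j\bar\zeta^{-\ell}$ near $p_j$. For $h\in C^\infty(\Sigma,\Hh)$, put $\lambda=\theta_yh$ and write the left side of \eqref{eq_dirac} as $\theta'_y\,A_yh$. By \eqref{eq_flat}, we have $A_yh=\qj\,d\zeta\wedge dh$ near the poles. Hence $A_y$ is a smooth family of elliptic operators on the closed surface $\Sigma$. The function $e_y:=\theta_y^{-1}$, which corresponds to $\lambda=1$, is smooth on $\Sigma$.

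Up to terms of order zero, $A_y$ and its adjoint are Cauchy--Riemann operators. By the similarity principle \cite[Theorem~2.2]{FHS}, nonzero solutions on connected sets have isolated zeros of finite order.

\begin{lem}\label{lem_dim}
For every $y\in P$ we have $\dim_\Hh\ker A_y\geq\ell m$.
\end{lem}
\begin{proof}
The operator in \eqref{eq_dirac}, acting on smooth functions on $\Sigma$, has index zero. If $\Sigma$ is oriented, it is formally self-adjoint. Otherwise, its lift to the orientation cover splits into an even and an odd part. Left multiplication by $N$ exchanges the two parts and anticommutes with the symbol. So their indices are equal, and their sum is zero.

The principal parts of order at most $\ell$ at the poles form a space of quaternionic dimension $\ell m$. The obstruction to extending a principal part to a solution lies in the cokernel, and the extension is unique up to the kernel. Kernel and cokernel have the same dimension, and the claim follows.
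\end{proof}

We put
\[
\alpha_y(h,h'):=\overline{\theta_yh}\;df_y\;\theta_yh',\qquad \alpha_y(h):=\alpha_y(h,h).
\]
These are $1$-forms on $\Sigma^*$. Near a pole, a solution of $A_yh=0$ has an expansion $h=\sum_{n\geq0}\zeta^na_n$ with $a_n=\partial_1^nh(p_j)/n!\in\Hh$. There $\alpha_y(h)=\bar h\,\qj\,\zeta^{-2\ell}d\zeta\,h$. So the period of $\alpha_y(h)$ around the pole vanishes if and only if $(a_0,\dots,a_{2\ell-1})$ lies in the cone
\[
\mathcal C:=\Big\{a\in\Hh^{2\ell}\ \Big|\ \sum_{n=0}^{2\ell-1}\bar a_n\,\qk\,a_{2\ell-1-n}=0\Big\}.
\]
The defining map to $\im\Hh$ is a submersion at every $a\neq0$, so $\mathcal C\setminus\{0\}$ is a submanifold. For any smooth $h$, let $Jh\in(\Hh^{2\ell})^m$ be the list of the numbers $\partial_1^nh(p_j)/n!$ with $n<2\ell$.

We will use the following Runge-type statement, proved in Appendix~\ref{sec_appendix}.

\begin{lem}\label{lem_runge}
Let $y_0\in P$ and let $O\subseteq\Sigma$ be open and nonempty. Let $\mathcal Jh$ be a list of finitely many distinct derivatives $\partial_1^nh(z)$, taken in one fixed chart at each point $z$. For $y$ near $y_0$, there are continuous linear maps $S_y:(s,\xi)\mapsto h$ on smooth data, depending smoothly on $y$, such that $\mathcal Jh=\xi$ and $A_yh-s$ is supported in $O$.
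\end{lem}

\subsection{Closing the Periods}\label{sec_periods}
A \emph{skew-Hermitian form} on a right $\Hh$-vector space is a real bilinear $\Hh$-valued map with $\Pi(xa,wb)=\bar a\,\Pi(x,w)\,b$ and $\Pi(w,x)=-\overline{\Pi(x,w)}$. In particular, $\Pi(x,x)$ is imaginary.

\begin{lem}\label{lem_isotropic}
Let $\Pi_1,\dots,\Pi_b$ be skew-Hermitian forms on $\Hh^n$ with $n\geq b+2$. Then there is $x\neq0$ with $\Pi_i(x,x)=0$ for all $i$.
\end{lem}
\begin{proof}
Put $Q(x):=(\Pi_i(x,x))_i\in(\im\Hh)^b$. Let $x$ minimize $|Q|$ on the unit sphere, and suppose that $c:=Q(x)\neq0$. The equations $\Pi_i(x,w)=0$ and $\langle x,w\rangle_\Hh=0$ are $b+1$ quaternionic linear conditions, so they have a unit solution $w$. For $u\in\{1,\qi,\qj,\qk\}$, the vector $x\cos t+wu\sin t$ is a unit vector, and
\[
Q(x\cos t+wu\sin t)=c\cos^2t+\bar u\,Q(w)\,u\,\sin^2t .
\]
Minimality at $t=0$ gives $\langle c,\bar uQ(w)u\rangle\geq|c|^2$. But $\sum_u\bar u\,a\,u=0$ for every imaginary quaternion $a$. Summing over $u$ yields $0\geq4|c|^2$, a contradiction.
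\end{proof}

We call $(y,h)$ a \emph{closed solution} if $h\neq0$, $A_yh=0$, and $\alpha_y(h)$ is exact on $\Sigma^*$. For $y\in\partial P$, the pair $(y,e_y)$ is a closed solution. Closed solutions need not vary continuously with $y$, but approximate ones do.

\begin{lem}\label{lem_approx}
There is a compact set $\mathcal Z\subseteq P\times C^\infty(\Sigma,\Hh)$ of closed solutions with the following property. For every neighborhood $\mathcal N$ of $\mathcal Z$, there is a smooth family $h_y$, $y\in P$, with $(y,h_y)\in\mathcal N$ for all $y$ and $h_y=e_y$ on $\partial P$.
\end{lem}
\begin{proof}
Fix a quaternionic $L^2$ inner product on $C^\infty(\Sigma,\Hh)$. The space $H_1(\Sigma^*;\R)$ has dimension $b=1-\chi(\Sigma)+m=2m-2$. Fix smooth closed curves $\gamma_1,\dots,\gamma_b$ representing a basis, and put
\[
\Pi_{y,i}(h,h'):=\int_{\gamma_i}\alpha_y(h,h').
\]
These are skew-Hermitian forms. A nonzero solution $h$ is closed if and only if all $\Pi_{y,i}(h,h)$ vanish.

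Subdivide $P$ into cubes of side $1/n$. Call two vertices adjacent if they lie in a common cube. Each vertex has at most $3^k-1$ adjacent ones. Order the interior vertices, and for each of them choose successively $h^v\in\ker A_v$ such that
\[
\|h^v\|=1,\qquad \Pi_{v,i}(h^v,h^v)=0,\qquad \Pi_{v,i}(u,h^v)=0,\qquad\langle u,h^v\rangle_\Hh=0 .
\]
Here $i$ runs from $1$ to $b$, and $u$ runs through $e_v$ and the $h^w$ already chosen at adjacent vertices. The conditions involving $u$ are at most $3^k(b+1)$ quaternionic linear equations. Since
\[
\ell m-3^k(2m-1)\geq2m=b+2,
\]
Lemmas~\ref{lem_dim} and~\ref{lem_isotropic} provide $h^v$.

Let $t_v$ be a smooth partition of unity on $P$, with $t_v$ supported in the open cube of side $2/n$ centered at $v$. Let $t_\partial$ be the sum of the $t_v$ over the boundary vertices, and put
\[
h_y:=t_\partial(y)\,e_y+\sum_{v\notin\partial P}t_v(y)\,h^v .
\]
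Then $h_y=e_y$ on $\partial P$. For each $y$, the vertices with $t_v(y)\neq0$ are pairwise adjacent, and there are at most $2^k$ of them.

Now let $n\to\infty$ and $y_n\to y$. By elliptic estimates, the $h^v$ that occur in $h_{y_n}$ subconverge smoothly to unit vectors in $\ker A_y$. These limits are isotropic for the $\Pi_{y,i}$. They are orthogonal to each other and to $e_y$, both for the $\Pi_{y,i}$ and for the inner product. The term with $e_y$ survives only if $y\in\partial P$, and then $e_y$ is an isotropic solution as well. Hence $(y_n,h_{y_n})$ subconverges to a closed solution $(y,h)$ with $c^{-1}\leq\|h\|\leq c$. The constant $c$ depends only on $k$ and the norms of the $e_y$.

Let $\mathcal Z$ be the set of all closed solutions with these bounds. It is compact by elliptic estimates, and for large $n$ the family $h_y$ has the required property.
\end{proof}

\subsection{A Generic Family of Branched Surfaces}\label{sec_branched}
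\begin{prop}\label{prop_branched}
There are a smooth family $h_y\in C^\infty(\Sigma,\Hh)$ and a continuous family $F_y\in C^\infty(\Sigma^*,\R^3)$, $y\in P$, with $h_y=e_y$ and $F_y=f_y$ on $\partial P$, and with the following properties.
\begin{enumerate}[label=\roman*)]
\item The equations $A_yh_y=0$ and $dF_y=\alpha_y(h_y)$ hold, wherever defined, in a neighborhood of
\[
X_0:=\{(y,z)\in P\times\Sigma\mid h_y(z)=0\text{ or }z\text{ is a pole}\}.
\]
\item For all $v\in T\Sigma^*$ we have $|dF_y(v)-\alpha_y(h_y)(v)|\leq\frac12|\alpha_y(h_y)(v)|$. In particular, $F_y$ is an immersion away from the zeros of $h_y$.
\item The Willmore energy of this immersion is at most $\omega+3$.
\item For each $y$, the orders of the zeros of $h_y$ in $\Sigma^*$ add up to at most $k$. At each pole, $h_y$ vanishes to order at most $2\ell+k$.
\end{enumerate}
\end{prop}
\begin{proof}
We correct the family of Lemma~\ref{lem_approx}. All errors will be moved to places where $h_y$ is bounded away from zero.

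\underline{Step 1:} Fix two finite covers of $\mathcal Z$.\\
For each $(y_0,h_0)\in\mathcal Z$, choose an open disk $O$ with $\overline O\subseteq\Sigma^*$ and $h_0\neq0$ on $\overline O$. Apply Lemma~\ref{lem_runge} with $\mathcal J=J$. By compactness, we obtain finitely many open sets $\mathcal N_\beta$ covering $\mathcal Z$, disks $O_\beta$, uniformly bounded operators $S_y^\beta$ and a number $\delta_0>0$ such that
\[
|h|>2\delta_0\ \text{ on }\overline{O_\beta}\qquad\text{for all }(y,h)\in\mathcal N_\beta .
\]

Next, for each $(y_0,h_0)\in\mathcal Z$, choose disjoint closed coordinate disks centered at the poles and at the zeros of $h_0$. Let $D$ be their union, and let $D''\subseteq D'\subseteq D$ consist of strictly smaller concentric disks. Take the disks so small that those around the poles miss all $\overline{O_\beta}$, and $|h_0|<\delta_0$ on the others. By compactness, we obtain a second finite open cover $\mathcal N_i'$ of $\mathcal Z$, sets $D_i''\subseteq D_i'\subseteq D_i$ and a number $\delta_1>0$. For $(y,h)\in\mathcal N_i'$, we have $|h|<\delta_0$ on the disks of $D_i$ not centered at poles, and $|h|>\delta_1$ outside $D_i''$.

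Both covers are now fixed.

\underline{Step 2:} Correct the equation and the periods around the poles.\\
For $\eta\in(0,1)$, define $R(a):=\psi(|a|/\eta)\,\pi(a)$ for $a$ near $\mathcal C$. Here $\pi$ is the nearest point projection to $\mathcal C\setminus\{0\}$, and $\psi$ is a cutoff function equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. On a neighborhood of $\mathcal C$, the map $R$ is smooth, takes values in $\mathcal C$ and satisfies $|R(a)-a|\leq2\eta$. It fixes the points of $\mathcal C$ with $|a|\geq\eta$. We apply it at each pole separately.

Let $h_y$ be given by Lemma~\ref{lem_approx} for a small neighborhood $\mathcal N$. Let $\phi_\beta$ be a smooth partition of unity on $P$ subordinate to the sets $\{y\mid(y,h_y)\in\mathcal N_\beta\}$. Replace $h_y$ by
\[
h_y-\sum_\beta\phi_\beta(y)\,S_y^\beta\big(A_yh_y,\ Jh_y-R(Jh_y)\big).
\]
This changes nothing on $\partial P$. If we first take $\eta$ small and then $\mathcal N$ small, the correction is as small as we like in $C^\infty$, uniformly in $y$. Let $E_y$ be the union of the $\overline{O_\beta}$ with $y\in\supp\phi_\beta$. The new family satisfies
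\begin{equation}\label{eq_corrected}
A_yh_y=0\ \text{ outside }E_y,\qquad |h_y|>\delta_0\ \text{ on }E_y,\qquad Jh_y\in\mathcal C^m .
\end{equation}

\underline{Step 3:} Make the zeros generic.\\
Call a smooth family $u_y$ admissible if it vanishes near $\partial P$, $Ju_y=0$, and $A_yu_y$ is supported in $E_y$. Adding a small admissible family preserves \eqref{eq_corrected}.

Let $y$ be an interior point of $P$ and let $z_1,\dots,z_s\in\Sigma^*\setminus E_y$ be distinct. Apply Lemma~\ref{lem_runge} with a disk $O_\beta$ for which $\phi_\beta(y)>0$, and multiply by a cutoff function on $P$. This shows that admissible families attain arbitrary values of finitely many derivatives $\partial_1^nu_y(z_a)$. They also attain arbitrary values of finitely many coefficients $a_n$, $n\geq2\ell$, at the poles. Surjectivity is an open condition in $(y,z_1,\dots,z_s)$, so countably many admissible families suffice for all these points. We apply the parametric transversality theorem to their small convergent linear combinations.

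Zeros in $\Sigma^*$ of total order at least $k+1$ impose $4(k+1)$ real conditions on at most $k+2(k+1)$ variables. Vanishing to order greater than $2\ell+k$ at a pole imposes the $4(k+1)$ conditions $a_{2\ell}=\dots=a_{2\ell+k}=0$ on $k$ variables. So after an arbitrarily small admissible perturbation, neither occurs in the interior of $P$. On $\partial P$, the function $e_y$ vanishes only at the poles, to order $\ell$. This gives iv).

\underline{Step 4:} Integrate.\\
Let $\alpha$ be a $1$-form on $\Sigma^*$ that is exact on $D_i\cap\Sigma^*$. On the compact surface $\Sigma_i:=\Sigma\setminus\operatorname{int}D_i''$, let $u$ be the function of mean zero that minimizes $\|du-\alpha\|_{L^2}$ for a fixed metric. On each disk of $D_i$, take the primitive of $\alpha$ that has the same mean as $u$ on the corresponding annulus of $D_i\setminus D_i'$. Glue it to $u$ with a fixed cutoff function in this annulus, and call the result $T_i\alpha$. The operator $T_i$ is linear and has the following properties.
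\begin{itemize}
\item We have $dT_i\alpha=\alpha$ on $D_i'\cap\Sigma^*$.
\item If $\alpha$ is exact, then $dT_i\alpha=\alpha$ everywhere.
\item The form $dT_i\alpha-\alpha$ depends continuously on $\alpha|_{\Sigma_i}$ in $C^\infty$.
\end{itemize}

If $(y,h_y)\in\mathcal N_i'$, then $D_i$ misses $E_y$ by Step 1 and \eqref{eq_corrected}. So $\alpha_y(h_y)$ is closed on $D_i\cap\Sigma^*$ by Theorem~\ref{thm_KPP}. It is exact there because $Jh_y\in\mathcal C^m$. Let $\phi_i'$ be a partition of unity subordinate to the sets $\{y\mid(y,h_y)\in\mathcal N_i'\}$, and put
\[
F_y:=\sum_i\phi_i'(y)\,T_i\alpha_y(h_y).
\]
On $\partial P$, the difference $F_y-f_y$ is a constant, which we remove by a continuous family of translations. The zeros of $h_y$ and the poles lie in $D_i''$ whenever $y\in\supp\phi_i'$. Together with \eqref{eq_corrected}, this gives i).

Both $A_yh_y$ and $dF_y-\alpha_y(h_y)$ are supported in the region where $|h_y|\geq\min\{\delta_0,\delta_1\}$ and the distance to the poles is at least a fixed constant. As $(y,h_y)$ approaches $\mathcal Z$, the form $dF_y$ on this region becomes arbitrarily $C^1$-close to the exact form of a closed solution. The latter is uniformly nondegenerate there. This gives ii). It also shows that on this region the energy density of $F_y$ is uniformly close to $\tau(y)^2H_y^2\,d\mu_y$. Elsewhere the two densities are equal by Theorem~\ref{thm_KPP}. Now iii) follows from \eqref{eq_tau}.
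\end{proof}

\subsection{Removing Ends and Branch Points}\label{sec_surgery}
We now work at a single small scale $r$. In the following definition, $|dG|$ is the operator norm.

\begin{defn}
A map $G$ to $\R^3$ is \emph{$(\Lambda,r)$-regular} at $z$, with respect to a metric, if at $z$ we have $dG\neq0$ and
\[
|dG|\,|v|\leq\Lambda\,|dG(v)|\ \text{ for all }v,\qquad r|\nabla^2G|+r^2|\nabla^3G|\leq\Lambda\,|dG| .
\]
A map $\varphi$ on a closed subset of the closed Euclidean unit disk $\D$ is \emph{$\Lambda$-bounded} if $\|\varphi\|_{C^3}\leq\Lambda$ and $|d\varphi(v)|\geq|v|/\Lambda$ for all $v$.
\end{defn}

For a regular map, $\log|dG|$ has Lipschitz constant at most $\Lambda/r$. Hence, on a nearly Euclidean disk of radius between $r$ and $Rr$, regularity is equivalent to boundedness after rescaling the domain and applying a similarity of $\R^3$. The constants depend only on each other and on $R$. The Willmore energy of a $\Lambda$-bounded disk is bounded in terms of $\Lambda$.

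Fix a background metric on $\Sigma$ and a number $\rho>0$ such that the poles have mutual distance greater than $4\rho$. Balls of radius $2^{-j}\rho$ always refer to this metric. The next two lemmas are proved in Appendix~\ref{sec_appendix}.

\begin{lem}\label{lem_scale}
There are constants $\Lambda_*$ and $M_*$, depending only on $k$, such that the following holds for all sufficiently small $r$ and all $y\in P$. There is a set $Z_y\subseteq\Sigma$, containing the poles and the zeros of $h_y$, such that
\begin{enumerate}[label=\roman*)]
\item $Z_y$ has at most $M_*m$ points, and at most $M_*$ in each ball of radius $\rho$;
\item with respect to $g_y$, the map $F_y$ is $(\Lambda_*,r)$-regular at all points at distance at least $3r$ from $Z_y$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem_filling}
For all $j\geq0$ and $\Lambda\geq2$ there are $\eps>0$ and $\Lambda'$ with the following property. Let $Q$ be a $j$-simplex, let $\varphi:Q\to\Imm(\D,\R^3)$ be continuous, and put $\mathcal A:=\{1-\Lambda^{-1}\leq|x|\leq1\}$. Assume that
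\begin{enumerate}[label=\roman*)]
\item $\varphi_y$ is $\Lambda$-bounded on $\D$ for $y\in\partial Q$, and on $\mathcal A$ for all $y\in Q$;
\item $\|\varphi_y-\varphi_{y'}\|_{C^2(\mathcal A)}\leq\eps$ for all $y,y'\in Q$.
\end{enumerate}
Then $\varphi$ is homotopic to a family of $\Lambda'$-bounded immersions. The homotopy is constant over $\partial Q$ and near $\partial\D$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop_cube}]
Let $h_y$ and $F_y$ be as in Proposition~\ref{prop_branched}, and put $\lambda_y:=\theta_yh_y$. The constants $M_j,R_j,\Lambda_j,\eps_j$ below depend only on $k$. They are determined first. Then we choose $r$, and finally a triangulation of $P$.

\underline{Step 1:} Locate where the homotopy class has to be corrected.\\
Choose a continuous map $\nu:P\times\Sigma\to\Sp^3$ that is uniformly close to $1$, equal to $1$ over $\partial P$, and smooth and generic over the interior of $P$. Put
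\[
B_y:=\{z\in\Sigma^*\mid\lambda_y(z)\text{ is a negative multiple of }\nu_y(z)\}.
\]
Having $k+1$ points in $B_y$ imposes $3(k+1)$ conditions on $k+2(k+1)$ variables. By transversality, $B_y$ therefore has at most $k$ points for every interior $y$. On $\partial P$ it is empty. The set
\[
X:=X_0\cup\{(y,z)\mid z\in B_y\}
\]
is closed in $P\times\Sigma$.

Take $r$ small enough for Lemma~\ref{lem_scale}, and so small that every $f_y$ is $(2,r)$-regular everywhere. Each $y_*\in P$ has a neighborhood such that, for all $y$ in it:
\begin{itemize}
\item the slice of $X$ over $y$ lies within distance $r$ of $Z_{y_*}\cup B_{y_*}$;
\item $g_y$ is as close to $g_{y_*}$ as we wish;
\item at distance at least $3r$ from $Z_{y_*}$, the map $F_y$ is as $C^3$-close to $F_{y_*}$ as we wish, and in particular $(2\Lambda_*,r)$-regular.
\end{itemize}
Triangulate $P$ so finely that each simplex $\sigma$ lies in such a neighborhood of some point $y_\sigma$. Put $Z_\sigma:=Z_{y_\sigma}\cup B_{y_\sigma}$ and $g_\sigma:=g_{y_\sigma}$.

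\underline{Step 2:} Choose the disks.\\
For $\sigma\subseteq\partial P$ put $\Omega_\sigma:=\emptyset$. For every other simplex $\sigma$, of dimension $j$, we construct a union $\Omega_\sigma$ of disjoint closed $g_\sigma$-geodesic disks with radii in $[2r,R_jr]$. Let $\Omega_\sigma^-$ be obtained by decreasing each radius by $r$. We require the following.
\begin{enumerate}[label=(\alph*)]
\item The interior of $\Omega_\sigma^-$ contains the closed $3r$-neighborhood of $Z_\sigma$, and it contains $\Omega_{\sigma'}$ for every proper face $\sigma'$ of $\sigma$.
\item There are at most $M_jm$ disks, and each ball of radius $2^{-j-1}\rho$ meets at most $M_j$ of them.
\end{enumerate}
We argue by induction on $j$. Start with the disks of radius $4r$ around the points of $Z_\sigma$, and with $g_\sigma$-disks of twice the radius around the disks of all proper faces. As long as two disks have distance at most $2r$, replace them by one disk that contains both and has radius at most $2r$ plus twice the sum of their radii. Finally, increase all radii by $r$.

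There are fewer than $2^{j+1}$ proper faces. By Lemma~\ref{lem_scale} and (b) for the faces, the number of initial disks is bounded by a constant times $m$, and their number in a ball of radius $\frac34 2^{-j}\rho$ is bounded by a constant. A bounded number of mergers produces a disk of radius $O(r)$. For small $r$, such a disk is much smaller than these balls, so it can absorb only a bounded number of initial disks. This gives $R_j$ and $M_j$.

\underline{Step 3:} Construct a formal family.\\
The set
\[
\mathcal U:=\{(y,z)\mid z\in\operatorname{int}\Omega_\sigma^-\text{ for all }\sigma\not\subseteq\partial P\text{ with }y\in\sigma\}
\]
is open and contains $X$. Choose continuous cutoff functions $\chi_1,\chi_2$ with compact support in $\mathcal U$, such that $\chi_2=1$ near $X$ and $\chi_1=1$ on $\supp\chi_2$. Put
\[
\lambda':=(1-\chi_2)\lambda+\chi_2\nu,\qquad \Phi:=\bar\lambda'\,df\,\lambda'+(1-\chi_1)\big(dF-\bar\lambda\,df\,\lambda\big).
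\]
Both extend continuously over the poles. The function $\lambda'$ is nowhere a nonpositive multiple of $\nu$. Where $\chi_1<1$, we have $\lambda'=\lambda$. By Proposition~\ref{prop_branched}~ii), $\Phi$ is thus a map $P\to\Mon(\Sigma)$, and it equals $df$ on $\partial P$.

Moreover, $\Phi$ is homotopic to $df$ relative to $\partial P$. To see this, first scale the second term to zero. Then move $\lambda'$ linearly to $\nu$, and move $\nu$ linearly to $1$. Finally, by the choice of $\mathcal U$,
\begin{equation}\label{eq_support}
\Phi_y=dF_y\ \text{ near }\Sigma\setminus\operatorname{int}\Omega_\sigma^-\qquad\text{for }y\in\sigma\not\subseteq\partial P .
\end{equation}

\underline{Step 4:} Fill in the disks.\\
Put $G:=f$ on $\partial P$. We treat the remaining simplices in order of increasing dimension. For a $j$-simplex $\sigma$, we deform $\Phi$ relative to $\partial P$ and the simplices already treated, so that over $\sigma$ it is the differential of immersions $G_y$ with
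\begin{equation}\label{eq_goal}
G_y=F_y\ \text{ outside }\Omega_\sigma,\qquad G_y\ \text{ is }(\Lambda_j,r)\text{-regular on all of }\Sigma .
\end{equation}
We keep \eqref{eq_support} for all simplices not yet treated.

Let $\Delta$ be a disk of $\Omega_\sigma$, and let $\Delta^-$ be the corresponding disk of $\Omega_\sigma^-$. Over $\partial\sigma$, the immersions $G_y$ are already defined and regular. By (a), they agree with $F_y$ near the collar $\Delta\setminus\operatorname{int}\Delta^-$. Over all of $\sigma$, we have $\Phi_y=dF_y$ near this collar, and $F_y$ is regular there. By Theorem~\ref{thm_SH}, we can deform $\Phi$ on $\sigma\times\Delta$, relative to $\partial\sigma$ and the collar, into the differential of a family of immersions.

Identify $\Delta$ with $\D$ by rescaled normal coordinates. Fix one parameter in $\sigma$ and one point of $\partial\Delta$. Apply to the whole family the similarity of $\R^3$ that normalizes the value of $F$ to $0$ and $|dF|$ to $1$ at this parameter and point. The collar has relative width at least $1/R_j$. Hence hypothesis~i) of Lemma~\ref{lem_filling} holds with a constant $\Lambda$ that depends only on $R_j$, $\Lambda_*$ and the constants of the lower-dimensional simplices. Let $\eps_j$ be the number that the lemma provides for this $\Lambda$. Hypothesis~ii) holds if the triangulation is fine enough, by the last item of Step 1.

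Applying the lemma to every disk of $\Omega_\sigma$, we obtain \eqref{eq_goal} with a constant $\Lambda_j$ that depends only on $k$. These deformations are supported in $\Omega_\sigma$. By (a), this set lies in the interior of $\Omega_{\sigma''}^-$ for every simplex $\sigma''$ that has $\sigma$ as a proper face. By the homotopy extension property, the deformations extend over the higher simplices with supports in these interiors. So \eqref{eq_support} is preserved.

\underline{Step 5:} Conclude.\\
We obtain $G:P\to\Imm(\Sigma,\R^3)$ with $G=f$ on $\partial P$ and $dG\simeq df$ relative to $\partial P$. By Theorem~\ref{thm_SH}, $G$ is homotopic to $f$ relative to $\partial P$.

Let $y$ lie in a $j$-simplex $\sigma\not\subseteq\partial P$. The energy of $G_y$ outside $\Omega_\sigma$ is at most $\omega+3$, by Proposition~\ref{prop_branched}~iii). Each of the at most $M_jm$ disks contributes an amount bounded in terms of $\Lambda_j$ and $R_j$. Hence $W(G_y)\leq\omega+c_km$, with $c_k$ depending only on $k$.
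\end{proof}

\subsection{Proofs of the Main Results}
\begin{proof}[Proof of Theorem~\ref{thm_main}]
We may assume that all $c_j\geq1$, and we put $C_k:=c_0+\dots+c_k$. Apply Proposition~\ref{prop_cube} to the cells of $K\setminus L$ in order of increasing dimension, and extend each homotopy over $K$. After the $j$-cells have been treated, the union of $L$ and the $j$-skeleton is mapped into $I(\omega+C_jm)$.
\end{proof}

Corollary~\ref{cor_path} is the case $(K,L)=([0,1],\{0,1\})$.

\begin{proof}[Proof of Corollary~\ref{cor_homology}]
Every singular $k$-cycle of $\Imm(\Sigma,\R^3)$ is the image of a cycle of a finite $k$-dimensional complex. By Theorem~\ref{thm_main} with $L=\emptyset$ and energy level $0$, it is homologous to a cycle in $I(C_km)$. This gives surjectivity.

Suppose that a $k$-cycle in $I(\omega)$ bounds a chain in $\Imm(\Sigma,\R^3)$. The chain and its boundary are carried by a finite pair $(K,L)$ of dimension $k+1$, with $L$ mapped into $I(\omega)$. By Theorem~\ref{thm_main}, the cycle bounds in $I(\omega+C_{k+1}m)$. This gives injectivity.
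\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_flow}]
By Theorem~\ref{thm_main}, there is a homotopy from $f_0$ to a map $f_1$ into $I(C_km)$. Triangulate $K$ so that $W\circ f_0$ varies by at most $1$ on each simplex. Apply Proposition~\ref{prop_cube} to the cells $\sigma\times[0,1]$ in order of increasing dimension, keeping both ends of the homotopy fixed. By induction, the energy on $\sigma\times[0,1]$ is then at most
\[
\max\Big\{\max_\sigma W\circ f_0,\ C_km\Big\}+(c_1+\dots+c_{\dim\sigma+1})\,m .
\]
For $x\in\sigma$, this is at most $W(f_0(x))+3C_{k+1}m$.
\end{proof}

\appendix
\section{Appendix}\label{sec_appendix}

\begin{proof}[Proof of Lemma~\ref{lem_runge}]
On Sobolev spaces of high order, $(A_{y_0},\mathcal J)$ is a Fredholm operator. We claim that its range, together with the pairs $(s,0)$ with $s$ smooth and supported in $O$, spans the target.

An annihilating functional consists of a distribution $u$ that vanishes on $O$, and a linear combination $\Xi$ of the functionals in $\mathcal J$, such that $A_{y_0}^*u+\Xi=0$. Away from finitely many points, $u$ solves the adjoint equation. By unique continuation, $u$ is supported at these points.

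Suppose that $u\neq0$ at one of them, and let $u_{\mathrm{top}}(\xi_1,\xi_2)$ be the symbol of its part of highest order. The part of highest order of $A_{y_0}^*u$ has the symbol $(a_1\xi_1+a_2\xi_2)u_{\mathrm{top}}$, and $a_2$ is invertible by ellipticity. This polynomial involves $\xi_2$, whereas $\Xi$ involves only derivatives in $x_1$. This is a contradiction. Hence $u=0$ and $\Xi=0$, which proves the claim.

It follows that there is a finite-dimensional space $\mathcal S$ of smooth forms supported in $O$ such that $(h,s')\mapsto(A_yh-s',\mathcal Jh)$, with $s'\in\mathcal S$, is onto for $y=y_0$. For nearby $y$, this map has a right inverse that depends smoothly on $y$. By elliptic regularity, the right inverse acts continuously on smooth data.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_scale}]
Put $n_0:=2\ell+k$ and $M_*:=2k+2n_0+1$. The constant $\Lambda_*$ is determined below. It suffices to consider sequences $y_i\to y$ and $r_i\to0$, and to find the sets $Z_{y_i}$ along a subsequence.

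Let $z_0$ be a zero of $h_y$, of order $n\leq n_0$. By Proposition~\ref{prop_branched}~i), $A_{y_i}h_{y_i}=0$ in a fixed neighborhood of $z_0$. Choose isothermal coordinates and an orthonormal trivialization $\Hh\cong\C^2$, both depending smoothly on the parameter. In them the equation reads $\bar\partial h=bh$, where $b$ is real linear and uniformly bounded.

We recall the proof of the similarity principle. Put $a:=(bh)h^*/|h|^2$ where $h\neq0$, and $a:=0$ elsewhere. Then $a$ is a bounded complex matrix, and $\bar\partial h=ah$. On a small disk of fixed size, the Cauchy transform and a Neumann series give matrix functions $U_i$ with $\bar\partial U_i=aU_i$ and $|U_i-1|\leq\frac1{10}$. They are bounded in $W^{1,4}$, and $w_i:=U_i^{-1}h_{y_i}$ is holomorphic.

Along a subsequence, $U_i$ converges uniformly and $w_i$ converges to a holomorphic map $w$. This map vanishes at $z_0$ to order exactly $n$. After a constant unitary change of basis, both components of $w$ vanish at $z_0$ to order $n$. On a smaller disk, they have no other zeros. By Hurwitz's theorem, each component of $w_i$ has the form
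\[
u_i(z)\prod_{s=1}^n(z-z_{i,s}),
\]
where $z_{i,s}\to z_0$ and $u_i$ converges to a function without zeros.

Let $Z_{y_i}$ consist of the poles and of the $2n$ points $z_{i,s}$ for every zero $z_0$ of $h_y$. For large $i$, this set contains all zeros of $h_{y_i}$. By Proposition~\ref{prop_branched}~iv), it satisfies i).

Let $z$ lie in a small fixed neighborhood of a zero of $h_y$ or of a pole, at distance at least $3r_i$ from $Z_{y_i}$. By the product formula, or by continuity if $h_y$ does not vanish there, the values of $|h_{y_i}|$ on the ball of radius $r_i$ around $z$ differ by a factor bounded in terms of $n_0$. Rescale this ball to unit size and divide $h_{y_i}$ by $|h_{y_i}(z)|$. The rescaled equations converge smoothly to the Cauchy--Riemann equation. Interior estimates therefore bound the first and second derivatives at the center in terms of $n_0$.

The rescaled derivatives of $\theta_{y_i}$, divided by $|\theta_{y_i}(z)|$, are bounded in terms of $\ell$, because $z$ has distance at least $3r_i$ from the poles. Since $dF=\bar\lambda\,df\,\lambda$ near $z$, the map $F_{y_i}$ is $(\Lambda_*,r_i)$-regular at $z$ for large $i$, with $\Lambda_*$ depending only on $k$.

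Outside these neighborhoods, $F_{y_i}$ converges smoothly to an immersion. By Proposition~\ref{prop_branched}~ii), it is $(4,r_i)$-regular there for large $i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_filling}]
It suffices to construct a homotopy that is constant near $\partial\D$, stays uniformly bounded over $\partial Q$, and ends in a uniformly bounded family. Its restriction to $\partial Q$ can then be absorbed in a collar of $\partial Q$.

We first reduce to finitely many boundary conditions. The $\Lambda$-bounded smooth maps on $\mathcal A$ form a precompact set in $C^2$. Choose a finite $\eps$-net in this set. By ii), some member $\gamma$ of the net is $2\eps$-close to all $\varphi_y|_{\mathcal A}$. Fix a cutoff function $\psi$, supported in the interior of $\mathcal A$ and equal to $1$ on a closed annulus $\mathcal A'$ around its middle circle. If $\eps$ is small in terms of $\Lambda$, then
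\[
\varphi_y+t\,\psi\,(\gamma-\varphi_y),\qquad t\in[0,1],
\]
is a homotopy of immersions. It satisfies i) with a constant $\Lambda_1=\Lambda_1(\Lambda)$. We may thus assume that $\varphi_y=\gamma$ on $\mathcal A'$.

Let $\D'$ be the disk bounded by the middle circle of $\mathcal A$. Let $\mathcal F$ be the space of smooth immersions of $\D'$ that equal $\gamma$ on $\D'\cap\mathcal A'$. By Theorem~\ref{thm_SH}, $\mathcal F$ is weakly equivalent to $\Omega^2SO(3)$. This is a connected simple space whose homotopy groups are finitely generated, by Serre's theorem. Hence $\mathcal F$ is weakly equivalent to a CW complex with finitely many cells in each dimension \cite{Wall}.

The set $\mathcal K$ of $\Lambda_1$-bounded members of $\mathcal F$ is precompact in $C^2$. Cover it by finitely many small $C^2$-balls with centers in $\mathcal K$, and let $Y$ be the nerve of this cover. Convex combinations of the centers define a map $\iota:Y\to\mathcal F$, and a partition of unity defines a map $\kappa:\mathcal K\to Y$. If the balls are small enough, the straight-line homotopy from the inclusion of $\mathcal K$ to $\iota\circ\kappa$ consists of $2\Lambda_1$-bounded immersions. We may therefore assume that $\varphi|_{\partial Q}$ factors through $\iota$.

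Up to homotopy, $\iota$ maps $Y$ into a finite subcomplex of the CW model that contains its $j$-skeleton. Let $Y'\supseteq Y$ be the mapping cylinder of this map. Then $\iota$ extends to a $j$-connected map $Y'\to\mathcal F$, and $Y'$ is compact. Consequently, $\varphi$ is homotopic relative to $\partial Q$ to a family in the image of $Y'$.

This image is compact in $\mathcal F$, so its members are uniformly bounded. It depends only on $j$, $\Lambda$ and $\gamma$. Since there are only finitely many $\gamma$, we obtain $\Lambda'$.
\end{proof}

\end{document}
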